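\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\dgr}{\mathrm{d_{gr}}}
\newcommand{\Ball}{\mathrm{Ball}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{\bf Simple random walk on the uniform infinite planar quadrangulation: Brownian approximation at a polynomial rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We glue the uniform infinite planar quadrangulation (UIPQ) from unit squares and map it conformally onto the plane. Almost surely, in a large disc containing $N$ faces, the simple random walk follows a time-changed planar Brownian motion with relative error at most $N^{-\alpha}$, whatever its starting point. Harmonic functions and effective conductances are approximated with the same precision. The proof rests on a quantitative ergodic theorem for the Euclidean area of the UIPQ, which we obtain from the peeling process.
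\end{abstract}

\section*{Introduction}

This paper compares the simple random walk on a random planar map with the conformal structure of the map. We show that the two agree up to an error which is a negative \emph{power} of the number of faces. We first describe the setting.

Let $Q_n$ be uniform among rooted planar quadrangulations with $n$ faces. Its local limit $Q_\infty$ is the UIPQ \cite{Kri}, whose origin we denote by $\rho$. When each face is a unit square, $Q_\infty$ is a Riemann surface. This surface is conformally equivalent to $\C$ (see Section \ref{sec:blocks}, and \cite{GR} for triangulations). \emph{We identify $Q_\infty$ with $\C$, with $\rho=0$.} The identification is unique up to a rotation and a dilation. We write $B(x,R)$ for Euclidean discs, and $N(R)$ for the number of faces contained in $B(0,R)$. Two curves are \emph{within distance $r$} if they have increasing parametrizations which stay within Euclidean distance $r$ of each other.

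\begin{thm}[Main result]\label{main}
There is a constant $\alpha>0$ such that, for almost every $Q_\infty$, the following holds for all large $R$ and every vertex $x\in B(0,R)$. Start a simple random walk on $Q_\infty$ and a planar Brownian motion at $x$, and stop each when it leaves $B(0,R)$. Then they can be coupled so that, with probability at least $1-N(R)^{-\alpha}$, they are within distance
\[ R\cdot N(R)^{-\alpha}. \]
\end{thm}

The theorem and its proof also describe the electrical network.

\begin{cor}[Harmonic functions and conductances]\label{cor}
There are constants $\alpha',\sigma\in(0,\infty)$ such that almost surely, for all large $R$:

(i) For every $1$-Lipschitz $f:\C\to\mathbb R$, the discrete and the continuous harmonic extensions of $f$ to $B(0,R)$ differ by at most $R\,N(R)^{-\alpha'}$ at every vertex.

(ii) The effective conductance between $\{|z|\le R/2\}$ and $\{|z|\ge R\}$ differs from $2\pi\sigma/\log2$ by at most $N(R)^{-\alpha'}$.
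\end{cor}

Benjamini and Curien \cite{BC} proved that the walk on $Q_\infty$ is subdiffusive. They also found that its pioneer exponent is the one which the KPZ relation assigns to planar Brownian motion, and they pointed to resistances as a main difficulty. Gurel-Gurevich and Nachmias \cite{GN} then proved recurrence. For the uniform infinite triangulation, the displacement exponent $1/4$ was obtained in \cite{GM1,GH}.

Convergence to Brownian motion was first proved for mated-CRT maps, which are built from continuum data, by Gwynne, Miller and Sheffield \cite{GMS}; the time parametrization is in \cite{BG}. Combinatorial models were reached only recently. Holden \cite{H} and Holden and Yu \cite{HY} treat tree-weighted maps, and the preprints \cite{O2} obtain Liouville Brownian motion for tree-weighted and FK--Ising maps. The preprint \cite{O1} proves that uniformized FK maps, uniform maps among them, converge to Liouville quantum gravity. These are limit theorems in law or in probability. We know of no earlier rate of convergence for the walk on any of these combinatorial models.

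We use \cite{O1}, but only through a tightness statement which contains no rate and does not involve the walk (Proposition \ref{tight}). For this reason our exponents are not explicit. A KPZ computation in Section \ref{comments} suggests the true one.

\begin{conjecture}\label{conj}
The error in Corollary \ref{cor} (ii) is $N(R)^{-1/4+o(1)}$ in probability.
\end{conjecture}

On $\mathbb Z^d$, rates of homogenization come from stationarity together with independence in Euclidean space \cite{AS,AKM}. Neither is available here. The position of a face depends on the whole map. Moreover, energies are averages against Lebesgue measure, whereas $Q_\infty$ is stationary only under the counting measure. Our main tool is an ergodic theorem with a polynomial rate for Lebesgue averages (Theorem \ref{average}).

Here is the idea. Let $F$ be a local observable and let $m$ be the \emph{median} of its Lebesgue average over a ring around $\rho$. A ring whose average is at most $m$ is a pattern of probability at least $1/2$. The spatial Markov property lets us find copies of such patterns near \emph{every} point, at order $\log N$ different scales. Each scale absorbs a fixed fraction of the Lebesgue measure that remains, so the average of $F$ is at most $m+N^{-c}$. The reverse inequality is symmetric. Anisotropy is removed by also using copies that are turned inside out.

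We apply this to the energies of a cell problem and of its planar dual. This gives deterministic upper and lower bounds on the conductivity at each scale. A deterministic argument then shows that a gap $\delta$ between the two bounds becomes $C\delta^{10/9}$ when the size of the cells is raised to the power $11/10$. Since $10/9>11/10$, the gap decays polynomially.

Several ingredients are borrowed. Independent annuli around every point are used as in \cite{GM2}. The absorption of Lebesgue measure is a form of Doeblin's coupling argument. Comparing two dual subadditive energies is the strategy of Armstrong and Smart \cite{AS}, and Lemma \ref{divcurl} is a version of the div--curl lemma of Murat and Tartar. Anisotropy is also eliminated by a symmetry argument in \cite{O1}.

Section \ref{peeling} contains the probabilistic estimates, Section \ref{sec:average} the ergodic theorem, and Section \ref{homog} the homogenization argument. Theorem \ref{main} and Corollary \ref{cor} are deduced in Section \ref{proofs}. We end with some questions.

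\section{The peeling process}\label{peeling}

The constants $c,C\in(0,\infty)$ may change from line to line, and we omit integer parts. We write $\Ball(r)$ for the combinatorial ball around $\rho$ and $|q|$ for the number of faces of $q$. The graph distance $\dgr$ is extended to the surface by taking nearest vertices. The symbols $\diam$ and $\mathrm{dist}$ are Euclidean, and $\lambda B$ is the disc $B$ dilated by $\lambda$ about its centre.

\subsection{Known results}

\paragraph{Enumeration.} The number of rooted quadrangulations of the $2p$-gon with $n$ faces is
\[
\#\mathcal Q_{n,2p}=\frac{3^{n-p}(3p)!}{p!\,(2p-1)!}\cdot\frac1{m(m-1)}\binom m{n+2p},\qquad m=2n+p+1,
\]
see \cite[Section 1.1]{BC}. Put $Z_{2p}=\sum_n12^{-n}\#\mathcal Q_{n,2p}$. Gaussian estimates for the binomial coefficient give constants $C_{2p}$ such that
\begin{equation}\label{enum}
\#\mathcal Q_{n,2p}=C_{2p}12^nn^{-5/2}e^{O(p^2/n)}\quad(p\le\sqrt n),\qquad Z_{2p}\le Cp^{-3}C_{2p}.
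\end{equation}
The free distribution $\nu_{2p}$ gives mass $12^{-|q|}/Z_{2p}$ to $q$.

\paragraph{Peeling.} We use the face-by-face peeling of \cite{BC}, in which finite holes are filled at once. The half-perimeter increases by at most one at each step. The unexplored part is a UIPQ of a polygon, and given its perimeter it is independent of the explored part. Given their perimeters, the fillings of the holes are independent and free.

After $n$ steps, the perimeter and the volume are a.s.\ $n^{2/3+o(1)}$ and $n^{4/3+o(1)}$ \cite{BC}. Rescaled by $n^{2/3}$ and $n^{4/3}$, these two processes converge in the Skorokhod sense. The limiting perimeter is a spectrally negative $3/2$-stable process conditioned to stay positive \cite[Theorem 1 and Section 6]{CLG}.

\paragraph{Geometry.} Almost surely, $\Ball(r)$ has $r^{4+o(1)}$ vertices, all of degree $O(\log r)$, and after its finite holes are filled it is contained in $\Ball(r^{1+o(1)})$ \cite[Section 3]{BC}. By \cite[Theorem 3]{LL}, almost surely every simply connected finite union $q$ of faces containing $\rho$ satisfies
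\begin{equation}\label{iso}
|\partial q|\ge|q|^{1/4-o(1)}\qquad\text{as }|q|\to\infty .
\end{equation}
Finally $Q_\infty$ satisfies the mass transport principle on oriented edges, because $Q_n$ is invariant under uniform re-rooting.

\paragraph{Conformal tightness.} Let $\phi_n$ be the conformal map from the square-tiled surface $Q_n$ to the Riemann sphere which sends three independent uniform points to $0,1,\infty$.

\begin{proposition}[from \cite{O1}]\label{tight}
For all $\eps,\eta>0$ there is $\eps'>0$ such that for large $n$, with probability at least $1-\eta$, the following holds for all points $x,y$ of $Q_n$. Consider $n^{-1/4}\dgr(x,y)$ and the spherical distance between $\phi_n(x)$ and $\phi_n(y)$. If one of them is at most $\eps'$, then the other is at most $\eps$.
\end{proposition}

\begin{proof}
Let $M_n$ be the uniform map with $n$ edges associated with $Q_n$ by Tutte's bijection. Its flags are the triangles obtained by cutting the faces of $Q_n$ along both diagonals. Make the flags equilateral and uniformize with the same three points. The main theorem of \cite{O1}, at FK weight $q=1$, says two things about this embedding $\phi$. The largest spherical diameter of a flag tends to $0$ in probability. And for a deterministic sequence $s_n$, the set $\{(\phi(u),\phi(v),s_nd_{M_n}(u,v))\}$ converges in law, in the Hausdorff sense, to the graph of a metric inducing the topology of the sphere.

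By \cite{Leh}, the distances of $M_n$ and $Q_n$ differ uniformly by $o(n^{1/4})$ in probability. The diameter of $Q_n$ is of order $n^{1/4}$ \cite{LG,Mie}, so $s_n\asymp n^{-1/4}$. This proves the proposition for $\phi$. Now $\phi_n\circ\phi^{-1}$ fixes three points and is quasiconformal with a universal constant. Such maps and their inverses are equicontinuous.
\end{proof}

\subsection{Hulls and blocks}\label{sec:blocks}

We peel from an oriented edge $e$, starting with the face on its left. The \emph{hull of level $k$}, denoted by $H_k(e)$, is the closed region discovered when the half-perimeter first equals $2^k$. We omit $e$ when it is the root edge.

\begin{quote}
\underline{Algorithm}: During phase $k$, which leads from $H_k$ to $H_{k+1}$, choose a boundary vertex at minimal graph distance from $H_k$, and peel the boundary edge on its right. Ties are broken, and $\partial H_{k+1}$ is rooted, by a fixed rule which sees only the root of $\partial H_k$ and the part revealed during phase $k$.
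\end{quote}

A shortest path from $H_k$ to the current boundary lies in the revealed part, so this is a legitimate peeling. Let $\mathcal H_p$ be the set of maps which may have been discovered when the half-perimeter first equals $p$. A map $q\in\mathcal H_p$ is discovered if and only if it is a rooted submap of $Q_\infty$, and
\begin{equation}\label{law}
P(q\subset Q_\infty)=12^{-|q|}\frac{C_{2p}}{C_2},\qquad P(q\subset Q_n)=\frac{\#\mathcal Q_{n-|q|,2p}}{\#\mathcal Q_{n,2}} .
\end{equation}
In particular, an isomorphic image of a hull of level $k$ is again a hull of level $k$. By the results above, $4^{-k}|H_k|$ is tight and $|H_k|=4^{k+o(k)}$ a.s.

\begin{lemma}\label{transplant}
For every $\eta>0$ there is $C$ such that, for large $k$ and all $n\ge C4^k$, one can couple $Q_\infty$ and $Q_n$ so that $H_k\subset Q_n$ and $|H_k|\le\eta n$ with probability at least $1-\eta$.
\end{lemma}

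\begin{proof}
By \eqref{enum}, the two probabilities in \eqref{law} have ratio close to $1$ when $(|q|+p^2)/n$ is small. It remains to see that the events $\{q\subset Q_n\}$, for $q\in\mathcal H_p$ with $|q|<n/2$, are disjoint. If $q\ne q'$ both occur, the two explorations agree until they leave different holes unfilled. Then $q\cup q'=Q_n$, which is impossible.
\end{proof}

\emph{Block $k$} is the region $\mathcal B_k=\mathrm{int}(H_{k+3})\setminus H_k$. Its \emph{core} is the connected set $\Gamma_k=H_{k+2}\setminus\mathrm{int}(H_{k+1})$. As abstract tiled surfaces, blocks whose indices are at least $3$ apart are independent. We call $\mathcal B_k$ \emph{$\eps$-regular} if it is an annulus containing $\Gamma_k$ and:
\begin{itemize}
\item there is a conformal injection $f:\mathcal B_k\to\C$ such that $f(\Gamma_k)$ lies in the unit disc $\D$, and the $\eps$-neighbourhood of $f(\Gamma_k)$ lies in $f(\mathcal B_k)$;
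\item $\mathcal B_k$ contains a non-contractible cycle of at most $2^{k/2}/\eps$ edges.
\end{itemize}

\begin{lemma}\label{regular}
For every $\eta>0$ there is $\eps>0$ such that for large $k$, with probability at least $1-\eta$:

(a) $\dgr(H_k,\partial H_{k+1})\ge\eps2^{k/2}$;

(b) any two vertices of $H_k$ are joined inside $H_{k+1}$ by at most $2^{k/2}/\eps$ edges;

(c) $\mathcal B_k$ is $\eps$-regular.
\end{lemma}

\begin{proof}
(a) During phase $k$, let $d$ be the distance from $H_k$ to the current boundary. Vertices which join the boundary later are at distance greater than $d$. At each step, with conditional probability $1/12$, the revealed face covers both boundary edges at the chosen vertex and has a new fourth vertex. The chosen vertex then leaves the boundary. Hence $d$ increases after at most $2^{k+2}$ steps of this kind. By the scaling limit of the perimeter, the duration of the phase divided by $2^{3k/2}$ is bounded below in probability. This gives (a).

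(b) Place $H_{k+3}$ in $Q_n$ with $n=C4^k$. By Proposition \ref{tight}, for every $\eps'$ the number of graph balls of radius $\eps'2^{k/2}$ needed to cover $Q_n$ is tight. Cover $H_k$ by such balls, with $\eps'$ much smaller than the constant in (a), and join the centres of adjacent balls by geodesics.

(c) Apply (a) at levels $k$ and $k+2$. By Proposition \ref{tight}, the spherical distance between $\Gamma_k$ and the complement of $\mathcal B_k$ is bounded below. For $f$ we take $\phi_n$, followed by a stereographic projection from a point of that complement and by a dilation. Next, cover $\partial H_{k+1}$ by boundedly many small graph balls and join the centres of adjacent ones. This gives a graph of total length $O(2^{k/2})$. The balls and the geodesics have small images under $f$, so this graph contains a closed walk homotopic to $\partial H_{k+1}$ in $\mathcal B_k$. It therefore contains a non-contractible cycle.
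\end{proof}

The modulus of an $\eps$-regular block is bounded below in terms of $\eps$. By independence there are infinitely many disjoint regular blocks, so $Q_\infty$ is indeed conformally equivalent to $\C$.

\begin{lemma}\label{everywhere}
For every $\theta>0$ there is $\eta>0$ with the following property. For each large $k$, let $J_k\subset[k,\infty)$ be a set of at least $\theta k$ integers. For each $j\in J_k$, choose a property of the abstract block $j$ which has probability at least $1-\eta$ and may depend on $k$. Then a.s., for large $k$, every oriented edge of $\Ball(2^{200k})$ has at least $\theta k/6$ disjoint blocks, with indices in $J_k$, which have the chosen property.
\end{lemma}

\begin{proof}
Keep $m=\lceil\theta k/3\rceil$ indices in one residue class modulo $3$. For $\eta$ small, the root edge fails with probability at most $2^m\eta^{m/2}\le2^{-2000k}$. Consider the event that some edge of $\Ball(2^{200k})$ fails while $\Ball(2^{201k})$ has at most $2^{1000k}$ oriented edges. By mass transport, its probability is at most $2^{-1000k}$. We conclude with the Borel--Cantelli lemma and the volume growth.
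\end{proof}

\subsection{Euclidean size of the hulls}

\begin{lemma}\label{separation}
For every $\theta\in(0,1)$ there is $c>0$ such that a.s., for large $k$ and every edge $e$ of $\Ball(2^{200k})$, the following holds. The hull $H_{(1+\theta)k}(e)$ contains a cycle of at most $2^{(1+\theta)k/2}$ edges which surrounds all points within Euclidean distance $2^{ck}\diam H_k(e)$ of $H_k(e)$.
\end{lemma}

\begin{proof}
Lemmas \ref{regular} and \ref{everywhere} give $ck$ disjoint regular blocks with indices in $[k,(1+\theta/3)k]$. Moduli are superadditive. By Teichm\"uller's estimate, the two boundaries of an annulus of large modulus $m$ are at distance at least $e^{cm}$ times the diameter of the inner one. The cycle is taken from a regular block with index in $[(1+\theta/2)k,(1+2\theta/3)k]$.
\end{proof}

A disc $B$ of radius $R$ is \emph{$k$-fine} if every hull $H_k(e)$ which meets $2B$ has diameter at most $R$. It is \emph{$k$-near} if $3B\subset\Ball(2^{100k})$. A $k$-fine disc is $k'$-fine for all $k'\le k$. Every face lies in a hull of each level. Hence, by Lemma \ref{separation}, a.s.\ for large $k$,
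\begin{equation}\label{shrink}
\begin{array}{c}\text{if $B$ is $k$-near and $(1+\theta)k$-fine, then all faces and all hulls of level $k$}\\ \text{which meet $2B$ have diameter at most $2^{-ck}R$.}\end{array}
\end{equation}

\begin{lemma}\label{fine}
Let $\theta\in(0,1/2)$. Almost surely, for large $j$ and $\diam H_j\le R\le\diam H_{2j}$, the disc $B(0,R)$ is $(1-\theta)j$-fine, and $B(0,3R)\subset H_{3j}\subset\Ball(2^{7j})$.
\end{lemma}

\begin{proof}
The inclusions follow from Lemma \ref{separation} and $|H_{3j}|=2^{6j+o(j)}$. Let $H=H_{(1-\theta)j}(e)$ meet $B(0,2R)$. Its boundary has at most $2^{j+1}$ edges, so by \eqref{iso} it does not contain $\Ball(2^{8j})$. Thus $\partial H$ meets this ball. It follows that $H$ lies in the filled ball of radius $2^{8j+1}$, and hence in $\Ball(2^{9j})$. So Lemma \ref{separation} applies to $e$. If $\diam H>R$, it gives a cycle of length at most $2^{(1-\theta^2)j/2}$ which surrounds $H_j$. This contradicts \eqref{iso}, because $|H_j|=4^{j+o(j)}$.
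\end{proof}

\subsection{Copies}

Let $\omega$ be a realization of the uniformized UIPQ and let $j$ be a level. Put $\zeta=z/\diam H_j$. The \emph{ring} of $(\omega,j)$ is the tiled annulus $\{1<|\zeta|<4\}$. A \emph{copy} of it is a conformal injection $g$ of the ring into another tiled plane domain which preserves the tiling (flat metric, vertices and edges) and satisfies, for some $\lambda\in\C\setminus\{0\}$,
\begin{equation}\label{copy}
\Big|\frac{g'(\zeta)}{\lambda}-1\Big|\le\frac1{100}\quad\text{(\emph{direct} type)}\qquad\text{or}\qquad\Big|\frac{\zeta^2g'(\zeta)}{\lambda}-1\Big|\le\frac1{100}\quad\text{(\emph{inverted} type)}.
\end{equation}
The \emph{size} of the copy is $|\lambda|$.

\begin{proposition}\label{copies}
For every $\theta>0$ there are $L,c>0$ with the following property. For each large $k$, let $J_k\subset[k,2k]$ be a set of at least $\theta k$ integers. For each $j\in J_k$, choose a type and an event $E_{k,j}$ of probability at least $1/3$. Then a.s., for large $k$ and every edge $e$ of $\Ball(2^{200k})$, there are at least $ck$ radii $t_i$ with
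\[ t_{i+1}\ge4t_i,\qquad\diam H_{\min J_k}(e)\le t_i\le\diam H_{\max J_k+L}(e), \]
and there are copies $g_i$ of size at least $ct_i$, such that the image of $g_i$ lies in $\overline B(z,t_i)$ for every $z\in H_{\min J_k}(e)$. Each $g_i$ is a copy, of the chosen type, of some $(\omega,j)$ with $j\in J_k$ and $\omega\in E_{k,j}$.
\end{proposition}

\begin{proof}
Fix a large $j$, a type, and an event $E$ of probability at least $1/3$. The constants below depend on none of them. In Step 1, each assertion fails with probability at most $1/100$.

\emph{Step 1: we put the ring on a sphere and puncture the sphere.} By Lemma \ref{regular} and the independence of blocks, there are $L_0$ and $\eps$ such that $\{|\zeta|\le10^6\}\subset H_{j+L_0}$, and such that the ring is at graph distance at least $\eps2^{j/2}$ from $\rho$ and from $\partial H_{j+L_0+1}$. Let $n_0=C4^j$ with $C$ large, and let $n\in[n_0,2n_0]$. By Lemma \ref{transplant} we may place $H_{j+L_0+1}$ in $Q_n$, where it occupies a small fraction of the edges.

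For the inverted type, let $e_*$ be the root edge. For the direct type, let $e_*$ be an independent uniform oriented edge, which then falls outside this hull. In both cases $(Q_n,e_*)$ is uniform. Let $w$ be the origin of $e_*$, and let $\Phi$ be $\phi_n$ followed by the stereographic projection from $\phi_n(w)$. Apply Koebe's distortion theorem in $\{|\zeta|<10^6\}$, to $\Phi$ in the direct case and to $1/(\Phi-\mathrm{const})$ in the inverted case. It shows that $\Phi$ satisfies \eqref{copy} on the ring, with $1/1000$ in place of $1/100$.

By Proposition \ref{tight}, the spherical distances from the ring to $w$, to $\rho$ and to $\partial H_{j+L_0+1}$ are bounded below. The ring separates the last two, so its spherical diameter is bounded below. Hence its graph diameter is at least $c2^{j/2}$.

Now let $p\in[\eps_12^j,4\eps_12^j]$. By Lemma \ref{transplant} and Lemma \ref{regular} (b), the rooted map $(Q_n,e_*)$ has a submap $q\in\mathcal H_p$ of graph diameter at most $C(\eps_12^j)^{1/2}$. Fix $\eps_1$ small. Then $q$ is at graph distance at least $c2^{j/2}$ from the ring. Moreover $\Phi(Q_n\setminus q)$ contains a disc $10^6$ times larger than a concentric disc containing the ring. By Koebe's theorem again, every conformal injection of $Q_n\setminus q$ into $\C$ satisfies \eqref{copy} on the ring.

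Call a quadrangulation of a polygon a \emph{carrier} if it contains the ring of some $\omega\in E$ in such a way that:
\begin{itemize}
\item the graph diameter of the ring, and its graph distance to the boundary, are at least $c2^{j/2}$;
\item every conformal injection of the interior into $\C$ restricts to a copy of the chosen type.
\end{itemize}
We have shown that, with probability at least $1/5$, $(Q_n,e_*)$ is obtained by gluing a carrier to an element of $\mathcal H_p$.

\emph{Step 2: carriers are frequent.} Let $\gamma_m$ be the number of carriers of perimeter $2p$ with $m$ faces. Step 1 gives $\frac15\#\mathcal Q_{n,2}\le\sum_{q\in\mathcal H_p}\gamma_{n-|q|}$. Multiply by $12^{-n}$ and sum over $n\in[n_0,2n_0]$. By \eqref{law} and \eqref{enum},
\[
c\,n_0^{-3/2}\le\sum_{q\in\mathcal H_p}12^{-|q|}\sum_m12^{-m}\gamma_m=\frac{C_2}{C_{2p}}Z_{2p}\,\nu_{2p}(\text{carriers})\le Cp^{-3}\,\nu_{2p}(\text{carriers}).
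\]
So $\nu_{2p}(\text{carriers})\ge c$ for all $p\in[\eps_12^j,4\eps_12^j]$.

\emph{Step 3: carriers in blocks.} Take $\eta$ from Lemma \ref{everywhere} and put $l=j+L-3$. The core $\Gamma_l$ contains the holes filled during phase $l+1$. A drop of the half-perimeter by an amount in $(\frac52\eps_12^j,3\eps_12^j)$ fills at most two holes, and the larger one has half-perimeter in $[\eps_12^j,4\eps_12^j]$. By the scaling limit of the perimeter, the number of such drops in this phase tends to infinity in probability as $j\to\infty$ and then $L\to\infty$. The fillings are independent and free. So for a large fixed $L$, the core contains a carrier with probability at least $1-\eta/2$.

In any ambient map, the ring of this carrier has graph diameter at least $c2^{l/2}$. Apply Proposition \ref{tight} to the map $f$ built in Lemma \ref{regular} (c). We find $\eps>0$ such that, with probability at least $1-\eta$, block $l$ is $\eps$-regular and its core contains a carrier whose ring has diameter at least $\eps$ under $f$. This is a property of the abstract block. By Lemma \ref{everywhere}, every edge of $\Ball(2^{200k})$ has $\theta k/6$ disjoint blocks with this property.

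For such a block put $t=\diam\Gamma_l$. By Koebe's theorem, $|(f^{-1})'|$ varies by a bounded factor on the $\eps/2$-neighbourhood of $f(\Gamma_l)$. So the copy has size at least $ct$. The core surrounds $z$, hence it lies in $\overline B(z,t)$. Finally the moduli of these blocks are bounded below, so that keeping one block out of $C$ gives $t_{i+1}\ge4t_i$.
\end{proof}

\section{Averaging against the Euclidean area}\label{sec:average}

A \emph{local field of level $k$} is a measurable rule which assigns to each point $x$ of a uniformized quadrangulation a symmetric $2\times2$ matrix $A(x)$ of norm at most $k^3$, subject to the following condition. Let $g$ be a conformal injection which preserves the tiling. Suppose that its domain contains all hulls of level $k$ through $x$, and all faces touching a face of $x$. Suppose also that its image contains all hulls of level $k$ through $g(x)$. Then
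\[ A(g(x))=O\,A(x)\,O^{T},\qquad\text{where $O$ is the rotation by }\arg g'(x). \]
On a disc of radius $R$ we use the norm $\|\varphi\|=\sup|\varphi|+R\,\mathrm{Lip}(\varphi)$.

\begin{thm}\label{average}
For each $k$, let $A_k$ be a local field of level $k$. There are deterministic numbers $m_k$ and $c>0$ such that a.s., for large $k$, for every $k$-near and $1.01k$-fine disc $B$ and every Lipschitz function $\varphi$ on $B$,
\[
\Big|\int_B\varphi(x)\,\big(A_k(x)-m_k\mathrm{Id}\big)\,dx\Big|\le2^{-ck}\,\Leb(B)\,\|\varphi\| .
\]
\end{thm}

We begin with the deterministic part of the argument.

\begin{lemma}\label{absorb}
Let $F:2\D\to\C$ be measurable with $|F|\le1$, and let $s\le1/100$. Consider finitely many pairs $(\psi,t)$ with $t\le s$, $\int\psi=1$ and $t^2|\psi|+t^3|\nabla\psi|\le C_0$. Assume that for each $z\in\D$, there are $K$ of these pairs with $\operatorname{supp}\psi\subset\overline B(z,t)$, whose radii differ pairwise by a factor of at least $4$.

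If $\int\psi F=0$ for all pairs, then $|\int_\D\varphi F|\le C(s+e^{-cK})\|\varphi\|$. If $F$ and the functions $\psi$ are real and $\int\psi F\le0$ for all pairs, then $\int_\D\varphi F\le C(s+e^{-cK})\|\varphi\|$ for $\varphi\ge0$. The constants depend only on $C_0$.
\end{lemma}

\begin{proof}
Take a uniformly shifted grid of mesh $16s$, together with its dyadic subdivisions. Call a square \emph{good} if, for some pair, it contains $\operatorname{supp}\psi$ and has side in $[8t,16t)$. Let $n(z)$ be the number of good squares containing $z$.

For each of the $K$ pairs attached to $z$, the square of that size containing $z$ is good whenever $z$ lies in its concentric square of half the side. These $K$ events have probability $1/4$. They are independent, since they involve different binary digits of the shift. We can therefore fix a shift for which
\[ \Leb\{z\in\D:n(z)<K/8\}\le Ce^{-cK}. \]
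Each good square $S$ carries a function $\psi_S=\Leb(S)\psi$ of mean $1$ on $S$, with $|\psi_S|+\mathrm{side}(S)|\nabla\psi_S|\le C_1$.

Fix $\gamma>0$ much smaller than $C_1^{-2}$. Start from the density $\mu=1$ and treat the good squares in order of decreasing size. When $S$ is treated, replace $\mu$ by $\mu-\gamma\mu(z_S)\psi_S$, where $z_S$ is the centre of $S$.

We claim that, just before $S$ is treated, $\mu$ does not vanish on $S$ and satisfies $|\nabla\log\mu|\le4\gamma C_1/\mathrm{side}(S)$ there. Indeed, this bound implies $\mu(z_S)/\mu=1+O(\gamma C_1)$ on $S$. The step multiplies $\mu$ by $1-\gamma\psi_S\,\mu(z_S)/\mu$, whose logarithm then has gradient at most $4\gamma C_1/\mathrm{side}(S)$. Summing over the strict ancestors of a square proves the claim by induction.

Thus the step multiplies $|\mu|$ on $S$ by $1-\gamma\operatorname{Re}\psi_S+O(\gamma^2C_1^2)$, which is at most $2$. It multiplies $\int_S|\mu|$ by $1-\gamma+O(\gamma^2C_1^2)$, which is at most $1-\gamma/2$. Let $\Omega$ be the union of the grid squares contained in $\D$. By induction, the final density satisfies
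\[ \int_\Omega|\mu|\,(1-\gamma/2)^{-n}\le\pi,\qquad|\mu|\le2^{n}. \]
Use the first bound on $\{n\ge c'K\}$ and the second on $\{n<c'K\}$, with $c'$ small. This gives $\int_\Omega|\mu|\le Ce^{-cK}$.

On each grid square, $1-\mu$ is a linear combination of the functions $\psi$. In the real case $\mu$ stays positive, so the coefficients are positive. It remains to discard $\D\setminus\Omega$ and to replace $\varphi$ by a constant on each grid square. This costs $Cs\|\varphi\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{average}]
Write $A_k=a\,\mathrm{Id}+\left(\begin{smallmatrix}\operatorname{Re}\beta&\operatorname{Im}\beta\\ \operatorname{Im}\beta&-\operatorname{Re}\beta\end{smallmatrix}\right)$. Under a map $g$ as in the definition of local fields, $a$ is unchanged and $\beta$ is multiplied by $g'/\overline{g'}$. Fix a smooth radial probability density $\chi$ supported in $\{2<|\zeta|<3\}$.

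Let $J=[1.005k,1.007k]$. For $j\in J$, let $E^0_{k,j}$ be the event that all hulls of level $k$ meeting the ring of level $j$ have diameter at most $1/10$ in the coordinate $\zeta$. By Lemma \ref{fine} and \eqref{shrink}, its probability tends to $1$, uniformly in $j\in J$. We shall apply Proposition \ref{copies} three times, always with $J_k\subset J$ and $E_{k,j}\subset E^0_{k,j}$.

\emph{The field is reproduced in the copies.} Let $B$ have radius $R$ and let $z\in B$. Put $\eps=2^{-ck}$, with $c$ given by Lemma \ref{separation} for $\theta=0.005$. Among the hulls of level $k$ which meet $2B$, choose one, $H_k(e)$, which maximizes
\[ \diam H_k(e)-\eps\,\mathrm{dist}(z,H_k(e)). \]
The maximum is positive, so $z\in H_{1.005k}(e)$. We attach to $z$ the radii and the copies of this edge $e$. They satisfy $t_i\ge\diam H_k(e)/\eps$. By \eqref{shrink} at level $1.008k$, they also satisfy $t_i\le2^{-c'k}R$. By maximality, every hull of level $k$ which meets $\overline B(z,t_i)$ has diameter at most $2\eps t_i$. This is much less than the size of $g_i$, so the hulls which meet $g_i(\operatorname{supp}\chi)$ lie in the image of $g_i$. Together with $E^0_{k,j}$, this shows that the transformation rule for $A_k$ holds on $\operatorname{supp}\chi$.

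\emph{The scalar part.} Let $X_j=\int\chi a\,d^2\zeta$, computed in the ring of level $j$, and let $m_{k,j}$ be a median of $X_j$. Let $m_k$ be a median of the numbers $m_{k,j}$, $j\in J$. For at least half of the indices $j$, the event $E^0_{k,j}\cap\{X_j\le m_k\}$ has probability at least $1/3$. Take direct copies of these events, and define $\psi$ by $\psi\circ g_i=\chi/|g_i'|^2$. Then $\int\psi=1$ and $\int\psi\,(a-m_k)\le0$. The bounds on $\psi$ and $\nabla\psi$ follow from \eqref{copy} and Cauchy's estimates.

Lemma \ref{absorb}, with $K=ck$ and $s=2^{-c'k}$, gives the required upper bound on $\int_B\varphi\,(a-m_k)$ for $\varphi\ge0$. The factor $k^3$ is absorbed in the exponential. The events $\{X_j\ge m_k\}$ give the lower bound in the same way. A general $\varphi$ is split into its positive and negative parts.

\emph{The traceless part.} Let $\varpi=(\bar\zeta/\zeta)^2$, and put $Y_j=\int\chi\beta\,d^2\zeta$ and $Y_j'=\int\chi\varpi\beta\,d^2\zeta$. If $P(|Y_j|\le|Y_j'|)\ge1/2$, we take direct copies of this event and put $T=\chi\,(1-\varpi Y_j/Y'_j)$, with $0/0=0$. Otherwise we take inverted copies of the complementary event and put $T=\chi\,(\varpi-Y_j'/Y_j)$. In both cases $|T|\le2\chi$ and $\int T\beta=0$.

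Define $\psi$ by $\psi\circ g_i=T/(g_i')^2$. Then $\int\psi\beta=0$ and $\int\psi=\int T\,\overline{g_i'}/g_i'$. Since $\int\chi\varpi=0$, \eqref{copy} gives $|\int\psi|\ge1/2$ for both types. We normalize $\psi$ and apply Lemma \ref{absorb} to $\beta$.
\end{proof}

\section{Homogenization estimates}\label{homog}

In this section, statements about $Q_\infty$ hold almost surely for large $k$. We write $o_k$ for any quantity bounded by $C2^{-ck}$.

\subsection{The cell problem}

For functions $u$ on vertices and $v$ on faces, put
\[ du(e)=u(e^+)-u(e^-),\qquad dv(e)=v(\text{face left of }e)-v(\text{face right of }e). \]
In sums, each edge is counted once. The energies are $\En(u)=\sum du^2$ and $\En(v)=\sum dv^2$. A function $f$ on the plane may be read at the vertices or at the centres of the faces, which gives $df$ and $d^*f$. When it is used as a weight, it is read at the midpoint of the edge. We identify $\C$ with $\mathbb R^2$ and write $p^\perp=ip$.

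Let $\mathrm{St}(x)$ be the union of the faces incident to a vertex $x$. For holomorphic $f$,
\begin{equation}\label{star}
|df(e)|^2+|d^*f(e)|^2\le C\sum_{x\in\{e^-,e^+\}}\deg(x)\int_{\mathrm{St}(x)}|f'|^2 .
\end{equation}
Indeed, the value of $f$ at a vertex, or at the centre of a face, is its mean over the flat disc of radius $1/2$ around that point. The Poincar\'e inequality along the chain of $\deg(x)$ unit squares around $x$ compares these means, and the Dirichlet integral is conformally invariant.

Let $G(z)$ be the sum of the squared degrees of the vertices of the face containing $z$. By \eqref{star}, a set of edges carries energy at most $C\int|f'|^2G$, where the integral is over the faces touching these edges. On $k$-near discs, $G\le Ck^2$.

A face is \emph{inner} for a domain $D$ if its closure lies in $D$. A vertex is inner if all its faces are. For $f$ conformal near $D$, define a symmetric matrix by
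\[
p\cdot\ba(D,f)p=\frac1{\Leb(f(D))}\min\Big\{\sum_{e\subset D}du(e)^2:\ u=p\cdot f\text{ off the inner vertices}\Big\}.
\]
Define $\bb(D,f)$ in the same way with functions on faces. We omit $f$ when it is the identity.

We now make these matrices into local fields. Fix $c_0>0$ such that Lemma \ref{separation}, from level $0.99k$ to level $k$, holds with the factor $2^{3c_0k}$. Put $\eps_k=2^{-c_0k}$. Let $\varrho(x)$ be the largest conformal radius, seen from $x$, of a hull of level $k$ containing $x$. Let $f$ map a maximizing hull onto $\D$, with $f(x)=0$ and $f'(x)>0$. Put
\[ D(x)=f^{-1}(\eps_k\D),\qquad A_k(x)=\ba(D(x),f),\qquad A^*_k(x)=\bb(D(x),f). \]
If several hulls are maximizing, we average. If the result is undefined or has norm above $k^3$, we replace it by $0$. Both $A_k$ and $A_k^*$ are local fields. \emph{We denote by $a_k$ and $b_k$ the constants that Theorem \ref{average} assigns to them.}

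Let $x$ lie in a $k$-near and $1.01k$-fine disc, and put $r(x)=\eps_k\varrho(x)$. By Koebe's estimates, a conformal radius extended by $0$ outside its domain is $4$-Lipschitz, and so $\varrho$ is too. A hull of level $0.99k$ through a point $y\in B(x,\varrho(x))$ has diameter at most $\eps_k^3\varrho(y)\le5\eps_k^3\varrho(x)$. Hence
\begin{equation}\label{cellfine}
\text{all hulls of level $0.99k$ which meet $B(x,\varrho(x))$ have diameter at most $\eps_kr(x)$.}
\end{equation}
In particular, by \eqref{star}, the replacement by $0$ does not occur at $x$.

By Koebe's theorem, $f'/f'(x)=1+O(\eps_k)$ on $B(x,3r(x))$, and $D(x)$ lies between the two discs $D^\pm(x)=B(x,(1\pm C\eps_k)r(x))$. A correction supported on the inner vertices of a domain is allowed in any larger domain. By \eqref{star}, the additional edges and the change of coordinate cost an energy of at most $Ck^2\eps_kr(x)^2$. Therefore
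\begin{equation}\label{sandwich}
\ba(D^+(x))-o_k\le A_k(x)\le\ba(D^-(x))+o_k,
\end{equation}
and the same holds for $\bb$ and $A_k^*$.

\begin{lemma}\label{bounded}
Let $g_k$ be the constant that Theorem \ref{average} assigns to $\min(G,k^3)\mathrm{Id}$. For large $k$, the numbers $g_k$, $a_k$ and $b_k$ are at most a constant $\Lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{fine}, Theorem \ref{average} applies to $B=B(0,\diam H_{2k})$ at both levels $k$ and $k+1$. So $g_{k+1}-g_k=o_k$, and $(g_k)$ is bounded. For $x\in B$, by \eqref{sandwich} and \eqref{star}, the matrices $A_k(x)$ and $A_k^*(x)$ are bounded by $C$ times the average of $G$ over $2D^-(x)$. This average is bounded, by \eqref{cellfine} and Theorem \ref{average} at level $0.9k$. Now average over $x\in B$.
\end{proof}

\subsection{Flat discs}

Let $a,b\le\Lambda$. A disc is \emph{$(a,b,\eps)$-flat} if the following holds once it is rescaled to $\D$.
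\begin{itemize}
\item[(F1)] The faces meeting $2\D$ have diameter at most $\eps$, and their vertices have degree at most $\log^2(1/\eps)$.
\item[(F2)] $\int_\D\varphi G\le\Lambda\int_\D\varphi+\eps\|\varphi\|$ for every Lipschitz $\varphi\ge0$.
\item[(F3)] There are $\C$-valued functions $U$ on vertices and $V$ on faces, within $\eps$ of $z$ and equal to $z$ off the inner vertices and faces, such that for every Lipschitz vector field $\xi$,
\[
\sum_{e\subset\D}(\xi\cdot dU)^2\le a\int_\D|\xi|^2+\eps\|\xi\|^2,\qquad\sum_{e\subset\D}(\xi\cdot dV)^2\le b\int_\D|\xi|^2+\eps\|\xi\|^2 .
\]
\end{itemize}

\begin{proposition}\label{flat}
Every $k$-near and $1.01k$-fine disc is $(a_k,b_k,2^{-ck})$-flat.
\end{proposition}

\begin{proof}
Only (F3) remains to be proved, and we treat $U$; the construction of $V$ is identical. Rescale the disc to $\D$, so that $r(x)=o_k$ on $\D$ by \eqref{shrink}. Let $X=\{x:D^+(x)\subset\D\}$. For $x\in X$, let $z+\chi_x$ be the $\C$-valued harmonic extension of $z$ to the inner vertices of $D^+(x)$. By the maximum principle, $|\chi_x|\le3r(x)$. Put
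\[
W(e)=\frac1{1+C\eps_k}\int_X\frac{\mathbf 1_{e\subset D^+(x)}}{\Leb(D^+(x))}\,dx,\qquad U=z+\frac1{1+C\eps_k}\int_X\frac{\chi_x}{\Leb(D^+(x))}\,dx .
\]
The function $r$ is $4\eps_k$-Lipschitz, and edges are small by \eqref{cellfine}. So for $C$ large, $W\le1$ everywhere, and $W\ge1-o_k$ outside a boundary strip of width $o_k$.

Thus $dU(e)$ is a convex combination of the vectors $d(z+\chi_x)(e)$ with $e\subset D^+(x)$, and of $dz(e)$ with weight $1-W(e)$. Jensen's inequality and \eqref{star} give
\[
\sum_{e\subset\D}(\xi\cdot dU)^2\le\int_X\xi(x)\cdot\ba(D^+(x))\,\xi(x)\,dx+o_k\|\xi\|^2 .
\]
We conclude with \eqref{sandwich} and Theorem \ref{average}.
\end{proof}

The next two lemmas are deterministic. In them $\D$ is $(a,b,\eps)$-flat with $\eps$ small, and sums run over edges of $\D$. We write $X\simeq Y$ if $|X-Y|\le C\eps^\kappa M^C$. Here $\kappa>0$ is an absolute constant, and $M\ge1$ bounds the Lipschitz norms of the test functions and the energies of the discrete functions involved.

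We interpolate discrete functions as follows. Cut each unit square by the four lines at distance $1/4$ from its sides. This divides the surface into vertex pieces, face pieces, and one square of side $1/2$ centred on each edge.
\begin{itemize}
\item A function $u$ on vertices is taken constant on vertex pieces, affine in the direction of the edge on edge squares, and bilinear on face pieces.
\item A function $v$ on faces is taken constant on face pieces, and affine across the edge on edge squares. On a vertex piece it is interpolated radially towards the mean of its values on the surrounding faces.
\end{itemize}
Then $\int|\nabla u|^2\le C\En(u)$ and $\int|\nabla v|^2\le\log^C(1/\eps)\,\En(v)$. The Jacobian $\nabla u\wedge\nabla v$ vanishes outside the edge squares, and its integral over the square of $e$ is exactly $du(e)\,dv(e)$.

\begin{lemma}\label{divcurl}
Let $\xi$ be supported in $(1-10\eps)\D$, and let $u$ and $v$ be defined near its support. Then
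\begin{equation}\label{dc}
\sum du\,(\xi^\perp\cdot dV)\simeq\int\xi\cdot\nabla u,\qquad\sum(\xi\cdot dU)\,dv\simeq\int\xi^\perp\cdot\nabla v .
\end{equation}
If $u$ vanishes off the inner vertices, the first relation holds for every Lipschitz $\xi$. Moreover, for every Lipschitz $\xi$, the form $\Theta_\xi=\xi\cdot dU-a\,\xi^\perp\cdot dV$ satisfies
\begin{equation}\label{defect}
\sum(\xi\cdot dU)(\xi^\perp\cdot dV)\simeq\int_\D|\xi|^2,\qquad\sum\Theta_\xi^2\le a(ab-1)\int_\D|\xi|^2+C\eps^\kappa M^C .
\end{equation}
In particular $ab\ge1-C\eps^\kappa$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a component of $\xi$. By (F1), $\sum\varphi\,du\,dv\simeq\int\varphi\,\nabla u\wedge\nabla v$. If $v$ is within $C\eps$ of a linear function $\ell$, an integration by parts gives
\[ \Big|\int\varphi\,\nabla u\wedge\nabla(v-\ell)\Big|=\Big|\int(v-\ell)\,\nabla u\wedge\nabla\varphi\Big|\simeq0 . \]
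The same holds with $u$ and $v$ exchanged. This proves \eqref{dc}. Applying it to the two components of $U$ gives the first relation in \eqref{defect}, for $\xi$ supported in $(1-10\eps)\D$.

To remove the condition on the support, cut $\xi$ off in a boundary strip of width $\eps^{1/10}$. By (F3), $U$ and $V$ have energy $O(\eps^{1/10})$ in this strip. The bound on $\Theta_\xi$ follows by expanding the square, and the bound on $ab$ follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Closing the duality gap}

\begin{lemma}\label{gap}
There is $\kappa_0>0$ such that the following holds. Put $\delta=\max(ab-1,\eps^{\kappa_0})$ and $\tau=\max(2a-\tr\ba(\D),\eps^{\kappa_0})$. Then
\[ \tr\ba(\D)+a^2\tr\bb(\D)-4a\le C\,\delta\,\tau^{1/9}. \]
\end{lemma}

\begin{proof}
Let $s=\eps^{\kappa_1}$, where $\kappa_0\ll\kappa_1\ll\kappa$. All test functions below have norm at most $s^{-C}$. So the errors in $\simeq$, and the terms of order $\sqrt s\,\tau^{-C}\log^C(1/\eps)$, are smaller than $\tau^{10}$. We omit them.

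Let $p$ be a coordinate vector. The form $dv$ sums to zero around each vertex, and $du$ sums to zero around each face. So $\sum du\,dv$ does not depend on the values at inner vertices and faces. By \eqref{defect},
\begin{equation}\label{pairing}
\sum du\,dv\simeq\pi\qquad\text{if $u=p\cdot z$ and $v=p^\perp\cdot z$ off the inner vertices and faces.}
\end{equation}
By the Cauchy--Schwarz inequality, $p\cdot\ba(\D)p\ge1/b$, and so $\tau\le C\delta$. Using $U$ and $V$ as competitors gives $\ba(\D)\le a$ and $\bb(\D)\le b$. This proves the lemma when $\tau$ is bounded below. So we assume that $\tau$ is small, and put $t=\tau^{1/6}$ and $h=\tau^{1/9}$.

Let $u$ be the minimizer for $p\cdot\ba(\D)p$. It is harmonic at the inner vertices. So it has a conjugate $v$, with $dv=du$, on the faces meeting $(1-5\eps)\D$. Put
\[ w=u-p\cdot U,\qquad y=v-a\,p^\perp\cdot V . \]
Then $\En(w)=\En(p\cdot U)-\En(u)\le C\tau$. Also $dy=dw+\Theta_p$, so $\En(y)\le C\delta$. We shall show that $w$ and $y$ are much smaller than these energies suggest.

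\emph{Step 1: $aw+iy$ is almost holomorphic.} For a vector $q$ of bounded norm, put
\[ K(\varphi)=a|q|^2\int_\D\varphi-\sum\varphi\,(q\cdot dU)^2. \]
We have $K(1)\le\pi\,q\cdot(a-\ba(\D))q\le C\tau$. If $|\varphi|\le1$, then (F3) applied to $\sqrt{2\pm\varphi}\,q$ gives $2K(1)\pm K(\varphi)\ge0$. Hence $|K(\varphi)|\le C\tau$, and by polarization
\[ \sum(\xi\cdot dU)(p\cdot dU)=a\int\xi\cdot p+O(\tau\sup|\xi|). \]
For $\xi$ supported in $(1-s)\D$, write
\[ \sum(\xi\cdot dU)\,dv=\sum(\xi\cdot dU)(p\cdot dU)+\sum\Theta_\xi\,dw+a\sum dw\,(\xi^\perp\cdot dV). \]
Apply \eqref{dc} to the two outer sums, and \eqref{defect} to the sum containing $\Theta_\xi$. Since $\int\xi^\perp\cdot\nabla(p^\perp\cdot V)\simeq\int\xi\cdot p$, we obtain
\begin{equation}\label{CR}
\Big|\int\xi^\perp\cdot\nabla y-a\int\xi\cdot\nabla w\Big|\le C\sqrt{\tau\delta}\,\sup|\xi| .
\end{equation}

\emph{Step 2: $w$ and $y$ are small.} Let $\vartheta_t$ be a radial mollifier supported in $B(0,t)$. For $|x|\le1-3t$, let $\psi$ solve $-\Delta\psi=\vartheta_t(\cdot-x)$ in $\D$ with zero boundary values. Then $|\nabla\psi|\le C/t$. Cut $\psi$ off in a boundary strip of width $2s$, and let $\xi$ be the gradient of the result. We still have $|\xi|\le C/t$. The field $\xi^\perp$ is divergence free, so the first integral in \eqref{CR} vanishes. Since $w\in H^1_0(\D)$, we get
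\[ |w*\vartheta_t(x)|\le C\sqrt{\tau\delta}\,/t . \]
Next take for $\xi$ a constant vector times $(\vartheta_t*\vartheta_t)(\cdot-x)$, with $|x|\le1-5t$. By \eqref{CR} and the last bound,
\[ |\nabla(y*\vartheta_t*\vartheta_t)(x)|\le C\sqrt{\tau\delta}\,t^{-2}=C\sqrt\delta\,t. \]
Choose the additive constant in $v$ so that $y*\vartheta_t*\vartheta_t$ vanishes at $0$. Then $w*\vartheta_t*\vartheta_t$ and $y*\vartheta_t*\vartheta_t$ are both $O(\sqrt\delta\,t)$ on $(1-5t)\D$.

By \eqref{dc} and (F3), the integrals $\int\xi\cdot\nabla w$ and $\int\xi\cdot\nabla y$ are at most $C\sqrt\delta\,\|\xi\|_{L^2}$. So the gradients of $w*\vartheta_s$ and $y*\vartheta_s$ have $L^2$ norm at most $C\sqrt\delta$ on $(1-3s)\D$. Convolution with $\vartheta_t*\vartheta_t$ therefore changes these two functions by $O(\sqrt\delta\,t)$ in $L^2$. It follows that
\[ \int_{(1-h/2)\D}(w*\vartheta_s)^2+(y*\vartheta_s)^2\le C\delta t^2 . \]
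We deduce that
\begin{equation}\label{weighted}
\sum_{e\subset(1-3h/4)\D}w(e^+)^2\,|dz(e)|^2+y(\text{face left of }e)^2\,|d^*z(e)|^2\le C\delta t^2 .
\end{equation}
Indeed, \eqref{star} bounds this sum by an integral against $G$. In that integral, replace the discrete values first by the interpolated functions and then by their convolutions with $\vartheta_s$. By (F1), this costs at most $s^2\log^C(1/\eps)$. Then (F2) applies.

\emph{Step 3: two competitors.} Let $0\le\varphi\le1$ be equal to $1$ on $(1-2h)\D$ and to $0$ outside $(1-h)\D$, with Lipschitz constant $1/h$. Put
\[ u'=p\cdot U+\varphi w,\qquad v'=a\,p^\perp\cdot V+\varphi y. \]
Since $dw-dy=-\Theta_p$, the product rule gives
\[ du'-dv'=(1-\varphi)\Theta_p+h^{-1}\,O\big(|w||dz|+|y||d^*z|+\eps|dw|+\eps|dy|\big), \]
where the last term is present only near the support of $\varphi$. By \eqref{defect} and \eqref{weighted},
\[ \sum(du'-dv')^2\le C\delta h+C\delta t^2/h^2\le C\delta\tau^{1/9}. \]
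By \eqref{pairing}, the left side equals $\En(u')+\En(v')-2\pi a$. This is at least $\pi\big(p\cdot\ba(\D)p+a^2p^\perp\cdot\bb(\D)p^\perp-2a\big)$. Summing over the two coordinate vectors ends the proof.
\end{proof}

\begin{thm}\label{allflat}
There are constants $\sigma,c>0$ such that the following holds a.s.\ for large $R$. Put $\eps=N(R)^{-c}$. Then every disc $B(x,t)$ with $|x|\le3R$ and $\eps R\le t\le2R$ is $(\sigma,1/\sigma,\eps)$-flat.
\end{thm}

\begin{proof}
By Proposition \ref{flat} and Lemma \ref{divcurl}, $a_kb_k\ge1-o_k$. So $a_k$ and $b_k$ are bounded below. Put $\delta_k=(a_kb_k-1)_+$ and $l=\lfloor1.1k\rfloor$.

Let $B=B(0,\diam H_{2k})$ and $x\in B$, and consider the disc $D^-(x)$ defined at level $l$. By \eqref{cellfine} it is $0.99l$-fine, hence $1.01k$-fine. By Lemma \ref{fine} it is $k$-near. It is therefore $(a_k,b_k,2^{-ck})$-flat. By \eqref{sandwich} we have $A_l(x)\le a_k+o_k$ and $A_l^*(x)\le b_k+o_k$, and Lemma \ref{gap} gives
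\[ \tr A_l(x)+a_k^2\tr A_l^*(x)-4a_k\le C(\delta_k+o_k)\big(2a_k-\tr A_l(x)+o_k\big)^{1/9}. \]
Average over $x\in B$, using Theorem \ref{average} at level $l$ and Jensen's inequality. We obtain the following inequalities between deterministic numbers:
\[ a_l\le a_k+o_k,\qquad b_l\le b_k+o_k,\qquad a_l+a_k^2b_l-2a_k\le C\delta_k|a_k-a_l|^{1/9}+o_k . \]
Since $a_l+a_k^2b_l\ge2a_k\sqrt{a_lb_l}$, the last one yields
\begin{equation}\label{rec}
\delta_l\le C\delta_k\,|a_k-a_l|^{1/9}+o_k .
\end{equation}

Iterate along a sequence $k_{i+1}=\lfloor1.1k_i\rfloor$. The numbers $a_{k_i}$ decrease up to summable errors, so they converge to some $\sigma>0$. Then \eqref{rec} shows that $\delta_{k_i}\to0$.

Next, $a_l\ge1/b_l-o_k\ge1/b_k-o_k$, so $|a_k-a_l|\le C\delta_k+o_k$. Far along the sequence, \eqref{rec} thus becomes
\[ \delta_l\le C\delta_k^{10/9}+2^{-ck}\le\tfrac12\delta_k^{11/10}+2^{-ck}. \]
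Choose $c'\le c/2$ so that $\delta_k\le2^{-c'k}$ for one such $k$. By induction the same bound holds for all later terms. Consequently $a_k=\sigma+o_k$ and $b_k=1/\sigma+o_k$ along the sequence.

Given $R$, let $j$ be the largest integer with $\diam H_j\le R$. Then $4R\le\diam H_{2j}$ by Lemma \ref{separation}. By Lemma \ref{fine}, $N(R)\le|H_{3j}|\le2^{7j}$ and $B(0,4R)$ is $0.9j$-fine. By \eqref{shrink}, the hulls of level $0.8j$ which meet $B(0,8R)$ have diameter at most $2^{-cj}R$. Choose $k$ in our sequence with $j/2\le k\le0.6j$. If the constant $c$ of the statement is small enough, all the discs in the statement are $k$-near and $1.01k$-fine. Proposition \ref{flat} completes the proof.
\end{proof}

\section{Remaining proofs}\label{proofs}

\subsection{Exit from a flat disc}

\begin{lemma}\label{exit}
There is $\kappa_2\in(0,1)$ such that the following holds for small $\eps$, with $h=\eps^{\kappa_2}$. Suppose that $\D$ is $(\sigma,1/\sigma,\eps)$-flat and that $0$ is a vertex. Let $Y$ be the position of the simple random walk from $0$ when it first leaves $(1-h)\D$. Then $Y$ can be coupled with a uniform point of $\partial\D$ so that the two are at distance at most $Ch$.
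\end{lemma}

\begin{proof}
We first prove a H\"older estimate. Let $K$ be a large constant and let $s\ge\eps^{1/4}$. Let $u$ be harmonic on a disc $B(x,4Ks)\subset(1-h/4)\D$. By (F2) and \eqref{star}, for $s\le r\le3Ks$,
\[ \sum_{e\subset B(x,r)}|dz|^2+|d^*z|^2\le Cr^2 . \]
So Caccioppoli's inequality bounds the energy of $u$ in $B(x,2Ks)$ by $C(\osc_{B(x,4Ks)}u)^2$.

For $2s\le r\le Ks$, consider the edges which separate a face centred inside $B(x,r)$ from a face centred outside. They contain a connected circuit around $B(x,s)$. By the maximum principle, $\osc_{B(x,s)}u$ is at most the sum of $|du|$ over these edges. Integrate against $dr/r$ and use the Cauchy--Schwarz inequality:
\[ \log(K/2)\,\osc_{B(x,s)}u\le C\sqrt{\log K}\,\osc_{B(x,4Ks)}u . \]
Fix $K$ so that the oscillation is halved. Iterating, we get $\beta>0$ such that every $u$ which is harmonic at the inner vertices, with $|u|\le2$, satisfies
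\begin{equation}\label{holder}
\osc_{B(x,s)}u\le C(s/h)^\beta\qquad\text{for }|x|\le1-h/2\text{ and }\eps^{1/4}\le s\le h/4.
\end{equation}

Now let $f$ be the real or the imaginary part of $z^n$, with $1\le n\le1/h$. Let $u$ be the harmonic extension of $f$ to the inner vertices, and put $w=u-f(U)$. We have $df(U)=\nabla f\cdot dU+O(n^2\eps|dU|)$. By Lemma \ref{divcurl} with $ab=1$,
\[ \En(w)=-\sum dw\,df(U)\simeq-\sigma\sum dw\,(\nabla f^\perp\cdot dV)\simeq-\sigma\int\nabla f\cdot\nabla w=0 . \]
By the Poincar\'e inequality, $\|u-f\|_{L^2(\D)}\le C\eps^ch^{-C}$. Together with \eqref{holder}, this gives
\[ |u-f|\le C\big((s/h)^\beta+s/h+\eps^ch^{-C}/s\big)\qquad\text{on }(1-h/2)\D. \]
Take for $s$ a small power of $\eps$, and then take $\kappa_2$ much smaller. The right side is then at most $h^2$.

By optional stopping, $|E[Y^n]|\le Ch^2$ for $1\le n\le1/h$. Since $|Y|=1-h+O(\eps)$, the Erd\H os--Tur\'an inequality shows that the distribution function of $\arg Y$ is within $Ch$ of the uniform one. The quantile coupling has the required property.
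\end{proof}

\subsection{Coupling and conductances}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eps$ from Theorem \ref{allflat} and $h$ from Lemma \ref{exit}, and put $t=h^{1/4}R$. Let $x_0=x$, and let $x_{i+1}$ be the position of the walk when it next leaves $B(x_i,(1-h)t)$. Let $z_0=x$, and let $z_{i+1}$ be the position of the Brownian motion when it next leaves $B(z_i,t)$.

As long as $|x_i|\le3R$, the disc $B(x_i,t)$ is flat. So Lemma \ref{exit} couples the next increments within $Cht$, conditionally on the past. During the first $h^{-3/4}$ steps we thus have $|x_i-z_i|\le t$, until $z_i$ leaves $B(0,2R)$. The expected number of steps that $z_i$ needs to leave $B(0,2R)$ is at most $9R^2/t^2=9h^{-1/2}$. It therefore leaves within $h^{-3/4}$ steps with probability at least $1-9h^{1/4}$. On this event, the two curves are within distance $4t$ up to that step.

In this matching of the two curves, both exit times from $B(0,R)$ fall between the first times at which the Brownian motion has modulus at least $R-5t$ and at least $R+5t$. By the usual half-plane estimate, this piece of Brownian path has diameter at most $\sqrt{tR}$ with probability at least $1-C\sqrt{t/R}$. So the stopped curves are within distance $Ch^{1/8}R$ with probability at least $1-Ch^{1/8}$. Since $h$ is a fixed negative power of $N(R)$, the theorem follows.
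\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both extensions in (i) are expectations of $f$ at the exit point. So (i) follows from Theorem \ref{main}.

For (ii), rescale the flat disc $B(0,2R)$ to $\D$. Truncate $\log|U|$ to the interval $[\log(\frac14+\eps),\log(\frac12-\eps)]$, and normalize it to take the values $0$ and $1$ on the two sets. Apply (F3) to $\xi=\nabla\log|z|$, cut off within distance $\eps^{1/4}$ of the annulus. The energy of this function is at most $2\pi\sigma/\log2+C\eps^{1/4}$. Dirichlet's principle gives the upper bound.

The increments of $\frac1{2\pi}\arg V$ across the edges of the annulus form a unit flow between the two sets. By (F3) again, its energy is at most $\log2/(2\pi\sigma)+C\eps^{1/4}$. Thomson's principle gives the lower bound.
\end{proof}

\section{Comments and questions}\label{comments}

\subsection{The clock and the limiting surface}

Theorem \ref{main} compares the walk with the conformal structure of the \emph{same} quadrangulation, and only up to a time change. We have not proved a rate for the clock of the walk, nor for the convergence of the uniformized surface to Liouville quantum gravity. A first step towards the clock would be a converse to Lemma \ref{separation}. One would need to bound $\diam H_{(1+\theta)k}(e)/\diam H_k(e)$ from above by $2^{ck}$, uniformly in $e$, with $c$ small when $\theta$ is small.

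\subsection{Other models}

The law of the map enters only through Section \ref{peeling}, and Theorem \ref{average} applies to arbitrary local observables. We expect the same method to work for independent uniformly elliptic conductances. It should also apply to other maps which have a spatial Markov property and satisfy an analogue of Proposition \ref{tight}. We have not checked these extensions. We do not know the value of $\sigma$.

\subsection{KPZ}

The following argument is only heuristic. Rescale $B(0,R)$ to $\D$ and put $N=N(R)$. The KPZ relation \cite{KPZ} predicts that
\[ \sum_{\text{faces }f}\Leb(f)^x=N^{1-\Delta+o(1)},\qquad\text{where }x=\tfrac23\Delta^2+\tfrac13\Delta . \]
A local modification of the map near $f$ should change the difference between the discrete and the continuous conductance by an amount of order $\Leb(f)$. If these contributions are roughly independent, their total variance is the sum above with $x=2$. This gives $\Delta=3/2$ and a variance of order $N^{-1/2}$, which is Conjecture \ref{conj}. The error would then be the inverse of the graph diameter of the disc.

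\end{document}
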